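\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{The Littlewood--Offord problem for local Hamiltonians}
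\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The optimal bound in the polynomial Littlewood--Offord problem was recently established for commuting random signs. We prove it for non-commuting spins: if a $d$-local Hamiltonian on $n$ qubits contains $m$ terms of weight $d$ with disjoint supports, then each eigenvalue has multiplicity $O_d(2^n/\sqrt{m})$. We also treat qudits and quartic fermionic Hamiltonians.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $q \ge 2$ and let $H$ be a linear operator on $(\bC^q)^{\otimes n}$. The splitting $\End(\bC^q)=\bC \oplus \fsl_q$ gives a unique expansion $H=\sum_{T \subset [n]} H_T$, where $H_T \in \fsl_q^{\otimes T}$ acts on the tensor factors indexed by $T$. We call $H$ {\bf $d$-local} if $H_T=0$ for $|T|>d$. How large can an eigenspace of such an operator be?

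When $q=2$ and $H$ is diagonal, $H$ is a polynomial of degree at most $d$ in $n$ independent random signs, and we are asking for the largest probability with which it takes a single value. This is the {\bf polynomial Littlewood--Offord problem}, which goes back to \cite{RS,CTV}. The conjecture of Nguyen and Vu, in its strong form, predicts the bound $O_d(1/\sqrt{m})$ when the polynomial has $m$ monomials of degree $d$ on disjoint sets of variables. The linear case is due to Erd\H{o}s \cite{Er}, and the quadratic case to Kwan--Sauermann \cite{KS}. Meka--Nguyen--Vu \cite{MNV} came within a power of $\log m$ in all degrees, using work of Kane \cite{Ka} on the Gotsman--Linial conjecture (whose asymptotic form has since been proved \cite{OA}). Grebennikov \cite{Gr} recently proved the Nguyen--Vu conjecture in full. We show that the same bound holds for operators whose terms do not commute. Put $c_d=2^{6d+8} d$.

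\begin{theorem} \label{mainthm}
Let $d,m \ge 1$, and let $H$ be a $d$-local operator on $(\bC^q)^{\otimes n}$. Suppose that $H_T \ne 0$ for $m$ pairwise disjoint sets $T$ of size $d$. Then for every $\lambda \in \bC$ we have
\[
\frac{\dim \ker(H-\lambda)}{q^n} \le c_d \sqrt{\frac{q^d}{m}}.
\]
\end{theorem}

The dependence on both $m$ and $q$ is optimal (Example~\ref{ex:sharp}). Nothing is assumed about the sizes of the terms or the geometry of their supports, and $H$ need not be Hermitian. Theorem~\ref{thm:fermion} is a counterpart for fermions. We deduce Theorem~\ref{mainthm} from a statement about the {\bf square-free algebra} $\bA=\bC[x_1,\ldots,x_n]/(x_1^2,\ldots,x_n^2)$:

\begin{theorem} \label{thm:alg}
Let $f \in \bA$ be homogeneous of degree $d \ge 1$, and suppose that $m \ge 1$ pairwise disjoint monomials appear in $f$. Then $\dim \bA/(f) \le c_d \, 2^n/\sqrt{m}$.
\end{theorem}

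\subsection{Motivation}

These theorems bear on three subjects.

(a) Several inequalities for low degree functions on the Boolean cube have been extended to local Hamiltonians. Montanaro--Osborne \cite{MO} proved a hypercontractive inequality, and this yields tail bounds for the spectrum of any $d$-local Hamiltonian \cite[\S 3]{Mo}. Anticoncentration of the spectrum has been less well understood. For bounded short-range interactions on a lattice, it can be read off from central limit theorems \cite{HMH,BC}. Without such assumptions, we know of no earlier bound on the relative multiplicity of an eigenvalue that tends to $0$ with $m$, even for $d=q=2$. Theorem~\ref{mainthm} gives the optimal one. Equivalently, if an eigenspace fills a fraction $\epsilon$ of the space, then some set of $O_{d,q}(\epsilon^{-2})$ sites meets every $d$-body term.

(b) For diagonal $H$, Theorem~\ref{mainthm} recovers the bound $O_d(1/\sqrt{m})$ on point probabilities from \cite{Gr}. Our argument does not use the results of \cite{Gr} or \cite{OA}, and so gives another proof of the Nguyen--Vu conjecture for point probabilities. It does not recover the small-ball estimate that is also proved in \cite{Gr}; see Remark~\ref{rmk:open}.

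(c) Multiplication by $x_1+\cdots+x_n$ on $\bA$ has maximal rank in every degree \cite{St,Pr}, and so its cokernel has dimension $\binom{n}{\lfloor n/2 \rfloor}$. No homogeneous element of positive degree has a smaller cokernel, since a homogeneous Jordan chain meets each degree at most once. Theorem~\ref{thm:alg} says that every form of fixed degree with $\Omega(n)$ disjoint monomials attains this minimum up to a constant factor. This complements a theorem of Pouzet \cite{Po}, by which a form with sufficiently many disjoint monomials kills no non-zero element of bounded degree. Our result concerns degrees near $n/2$, which carry almost all of $\bA$.

\subsection{Overview of proof}

A degeneration replaces $H-\lambda$ by a polynomial in commuting operators of square zero, so the main task is Theorem~\ref{thm:alg}. Consider first the operator $L$ of multiplication by $x_1+\cdots+x_n$. The commutator $LL^*-L^*L$ acts in degree $j$ by the scalar $2j-n$, and therefore the kernel of $L$ lies in degrees $\ge n/2$. This is the starting point of \cite{Pr}. For forms of higher degree the conclusion is false: a sum of $n/d$ disjoint monomials of degree $d$ kills a monomial of degree $n/d$.

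We prove an averaged substitute. Define the {\bf slope} of a homogeneous ideal to be its mean degree minus $n/2$. We show that, after a suitable rescaling of $f$, any ideal killed by $f$ has slope $\Omega_d(\sqrt{m})$ for large $m$ (Theorem~\ref{thm:slope}). On the other hand, Poincar\'e duality shows that the slope of $\Ann(f)$ times its dimension is at most $d\,2^{n-1}$ (Proposition~\ref{prop:duality}). Comparing the two statements bounds the dimension.

Suppose, then, that $f$ kills an ideal $I$ of slope $\mu$. It is difficult to estimate anything on $I$, which is a small subspace in an unknown position. We therefore degenerate $I$ to a monomial ideal $M$. The price is that $f$ need not kill $M$: for instance, $x_1+x_2$ kills $(x_1-x_2)$, but not its initial ideal $(x_1)$. We control this loss with derivations. The ring $\bA$ carries the Euler derivations $\theta_i=x_i\,\partial/\partial x_i$, and differentiating a relation $f^r a=0$ leads to the relation $f^{r+1}\theta_i(a)=0$. Carrying out the degeneration one variable at a time, we deduce that a typical vector of $M$ lies in a Jordan block of $f$ of length $O(\mu+1)$ (Proposition~\ref{prop:degen}). This is the central step.

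It remains to see that these Jordan blocks must be long. We rescale the variables so that each one accounts for at most a fraction $1/m$ of $\|f\|^2$. If $\mu$ is small compared to $\sqrt{m}$, then on a typical monomial of $M$ the operator $f$ has size $\Omega_d(1)$, while its commutator with its adjoint has size $O_d(1/\sqrt{m})$. A trace identity shows that a nilpotent operator this close to being normal has Jordan blocks of length $\Omega_d(\sqrt{m})$.

\subsection{Notation and conventions}

We write $R$ for either $\bA$ or the complex exterior algebra $\Lambda$ on $x_1,\ldots,x_n$. Put $\eta=1$ in the first case and $\eta=-1$ in the second. The exterior algebra is needed only for \S\ref{ss:fermion}. A {\bf form} is a non-zero homogeneous element of $R$ of degree $d \ge 1$, where $d$ is required to be even if $R=\Lambda$; thus forms are central. All ideals are homogeneous, and hence two-sided.

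For $S \subset [n]=\{1,\ldots,n\}$, let $x_S$ be the product of the $x_i$ with $i \in S$, in increasing order. We give $R$ the Hermitian inner product, linear in the first argument, for which these monomials are orthonormal. For a matrix, $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\op}$ is the operator norm. If $\phi$ is a function of $S \subset [n]$, then $\bE\phi$ is its average. The bracket $[\,\cdot\,]$ around a statement is $1$ if the statement holds and $0$ otherwise.

\section{Slopes}

\begin{definition}
The {\bf slope} of a non-zero ideal $I$ of $R$ is
\[
\mu(I)=\frac{1}{\dim I} \sum_{j=0}^n \Big(j-\frac{n}{2}\Big) \dim I_j.
\]
\end{definition}

The slope of an annihilator is determined by its dimension:

\begin{proposition} \label{prop:duality}
Let $f$ be a form of degree $d$, and put $\epsilon=2^{-n} \dim \Ann(f)$. Then $\epsilon>0$ and
\[
\mu(\Ann(f))=\frac{d(1-\epsilon)}{2\epsilon}.
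\]
\end{proposition}

\begin{proof}
We have $\epsilon>0$ since $f$ kills $R_n$. Let $r_j$ be the rank of $f \colon R_j \to R_{j+d}$. The multiplication pairing into $R_n \cong \bC$ is perfect, so $r_j$ is also the rank of the bilinear map $(a,b) \mapsto fab$ on $R_j \times R_{n-d-j}$. Hence $r_j=r_{n-d-j}$, which gives $\sum_j (j-\frac{n}{2}) r_j=-\frac{d}{2}\sum_j r_j$. We also have $\sum_j (j-\frac{n}{2}) \dim R_j=0$. Subtracting, we obtain
\[
\sum_j \Big(j-\frac{n}{2}\Big) \dim \Ann(f)_j=\frac{d}{2}\sum_j r_j=\frac{d}{2}(1-\epsilon)2^n. \qedhere
\]
\end{proof}

For a non-zero monomial ideal $M$, we write $\bE_M \phi$ for the average of $\phi(S)$ over those $S$ with $x_S \in M$. A real function $\phi$ is {\bf $\kappa$-Lipschitz} if adding one element to $S$ changes $\phi(S)$ by at most $\kappa$.

\begin{proposition} \label{prop:harris}
Let $M$ be a non-zero monomial ideal and let $\phi$ be $\kappa$-Lipschitz. Then $|\bE_M \phi-\bE\phi| \le \kappa\,\mu(M)$.
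\end{proposition}

\begin{proof}
Harris's inequality \cite{Ha} states that $\bE(\alpha\beta) \ge \bE\alpha \cdot \bE\beta$ for weakly increasing real functions $\alpha$ and $\beta$ on the subsets of $[n]$. Apply it with $\alpha(S)=[x_S \in M]$ and $\beta(S)=\kappa|S| \pm \phi(S)$. We find $\bE_M \beta \ge \bE\beta$, that is, $\kappa\,\mu(M) \pm (\bE_M\phi-\bE\phi) \ge 0$.
\end{proof}

\section{Euler derivations}

In this section, $f$ is a fixed form.

\begin{definition}
The $i$th {\bf Euler derivation} of $R$ is the linear map $\theta_i$ given by $\theta_i(x_S)=[i \in S]\,x_S$.
\end{definition}

The identity $\theta_i(ab)=\theta_i(a)b+a\theta_i(b)$ holds on monomials, and hence in general. The $\theta_i$ are commuting idempotents that preserve degree. A subspace is stable under all of them exactly when it is spanned by monomials. The next observation is familiar from differential algebra; compare \cite{Se}.

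\begin{proposition} \label{prop:leibniz}
If $f^r a=0$, then $f^{r+1}\theta_i(a)=0$.
\end{proposition}

\begin{proof}
Since $f$ is central, $0=\theta_i(f^{r+1}a)=(r+1)\theta_i(f)f^r a+f^{r+1}\theta_i(a)$.
\end{proof}

\begin{definition}
Let $I$ be an ideal. Its {\bf total rank} is $\rho(I)=\sum_{r \ge 1} \dim f^r I$. If $I$ is stable under $\theta_i$, its $i$th {\bf bias} $b_i(I)$ is the trace of $2\theta_i-1$ on $I$. For any $i$, we put
\[
I^{(i)}=(I \cap \ker \theta_i) \oplus \theta_i(I).
\]
\end{definition}

The sum defining $\rho(I)$ is finite because $f$ is nilpotent; a Jordan block of length $\ell$ contributes $\binom{\ell}{2}$. The space $I^{(i)}$ is the initial ideal of $I$ with respect to the degree in $x_i$, of the kind used in geometric vertex decomposition \cite{KMY}.

\begin{proposition} \label{prop:step}
Let $I$ be an ideal and let $I'=I^{(i)}$.
\begin{enumerate}
\item[(a)] $I'$ is a $\theta_i$-stable ideal with the same Hilbert function as $I$.
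\item[(b)] If $I$ is $\theta_j$-stable, then so is $I'$, and $b_j(I')=b_j(I)$.
\item[(c)] We have $b_i(I') \ge 0$ and $\rho(I') \le \rho(I)+b_i(I')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\theta=\theta_i$. The space $I'$ is graded and $\theta$-stable. Multiplication by $x_j$ commutes with $\theta$ for $j \ne i$, and so preserves $I'$. Multiplication by $x_i$ kills $\theta(I)$, and sends $a \in I \cap \ker\theta$ to $x_i a=\theta(x_i a) \in \theta(I)$. Thus $I'$ is an ideal.

Consider the subspace
\[
G=\{a \in I \mid \theta(a) \in I\}=(I \cap \ker\theta) \oplus (I \cap \im\theta).
\]
It is $\theta$-stable and lies in both $I$ and $I'$. Hence $\theta$ induces a map
\[
\bar\theta \colon I/G \to I'/G.
\]
This map is surjective since $I'=G+\theta(I)$. It is injective since $\theta(a) \in G$ implies $\theta(a) \in I$. It also preserves degree, which proves (a). If $I$ is $\theta_j$-stable, then so are $G$ and $I'$, and $\bar\theta$ commutes with $\theta_j$. This proves (b).

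Put $e=\dim I/G$. Multiplication by $x_i$ embeds $I \cap \ker\theta$ into $I \cap \im\theta$, and so
\[
0 \le e=\dim\theta(I)-\dim(I \cap \im\theta) \le \dim\theta(I)-\dim(I \cap \ker\theta)=b_i(I').
\]
Let $K_r=\Ann(f^r)$. Let $e_r$ be the dimension of the image of $I \cap K_r$ in $I/G$, and let $e'_r$ be the dimension of the image of $I' \cap K_r$ in $I'/G$. Then
\[
\dim f^r I=\dim I-\dim(G \cap K_r)-e_r,
\]
and the same formula holds with $I'$ and $e'_r$. Therefore $\dim f^r I'-\dim f^r I=e_r-e'_r$. By Proposition~\ref{prop:leibniz}, $\theta$ maps $I \cap K_r$ into $I' \cap K_{r+1}$. As $\bar\theta$ is injective, we get $e_r \le e'_{r+1}$. Choosing $N$ with $f^N=0$, we conclude that
\[
\rho(I')-\rho(I)=\sum_{r=1}^N (e_r-e'_r)=e_N-e'_1+\sum_{r=1}^{N-1}(e_r-e'_{r+1}) \le e. \qedhere
\]
\end{proof}

\begin{proposition} \label{prop:degen}
Let $I$ be a non-zero ideal. Then $\mu(I) \ge 0$, and there is a monomial ideal $M$ with the same Hilbert function as $I$ such that
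\[
\rho(M) \le \rho(I)+2\mu(I)\dim I.
\]
\end{proposition}

\begin{proof}
Define $I(0)=I$ and $I(i)=I(i-1)^{(i)}$, and let $M=I(n)$. By Proposition~\ref{prop:step}(a,b), the ideal $I(i)$ is stable under $\theta_1,\ldots,\theta_i$ and has the Hilbert function of $I$. Thus $M$ is a monomial ideal. Part (b) also shows that $b_i(I(i))=b_i(M)$. Part (c) now gives $b_i(M) \ge 0$ and $\rho(M) \le \rho(I)+\sum_i b_i(M)$. Finally,
\[
\sum_{i=1}^n b_i(M)=\sum_{x_S \in M}(2|S|-n)=2\mu(I)\dim I. \qedhere
\]
\end{proof}

\section{Spread forms}

Let $h=\sum_T h_T x_T$ be a form of degree $d$. For $0 \le u \le d$, its $u$th {\bf flattening} $F_u$ is the matrix with rows indexed by the sets $J$ of size $d-u$, columns indexed by the sets $U$ of size $u$, and entries $\langle h,x_J x_U \rangle$. Let $v_U$ be the column indexed by $U$, and put
\[
w_U=\|v_U\|^2=\sum_{T \supset U}|h_T|^2.
\]

\begin{definition} \label{def:spread}
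Let $\delta>0$. The form $h$ is {\bf $\delta$-spread} if:
\begin{itemize}
\item[(S1)] $\|h\|=1$.
\item[(S2)] $\|\theta_i(h)\|^2 \le \delta$ for all $i$.
\item[(S3)] In the case $R=\Lambda$, we have $\|F_u\|_{\op}^2 \le \delta$ for all odd $u$.
\end{itemize}
\end{definition}

Conditions (S1) and (S2) imply
\begin{equation} \label{eq:weights}
\sum_{|U|=u} w_U=\binom{d}{u}, \qquad \sum_{|U|=u,\ i \in U} w_U \le \binom{d-1}{u-1}\delta.
\end{equation}

We produce spread forms by minimizing a norm along an orbit, following Kempf--Ness \cite{KN}; Derksen \cite{De} uses a similar minimization in connection with slice rank. Let $\cG$ be the group of invertible diagonal $n \times n$ matrices if $R=\bA$, and $\GL_n(\bC)$ if $R=\Lambda$. It acts on $R$ by graded automorphisms, and its unitary elements act by isometries.

\begin{proposition} \label{prop:scale}
Let $f$ be a form of degree $d$, with $d \le 4$ if $R=\Lambda$. Suppose that for each $g \in \cG$, there are $m \ge 1$ pairwise disjoint monomials appearing in $gf$. Then there is a $(1/m)$-spread form $h$ of degree $d$ with $\dim\Ann(f) \le \dim\Ann(h)$.
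\end{proposition}

\begin{proof}
The unitary elements of $\cG$ form a compact group. Hence there is $c>0$ such that, for each unitary $k \in \cG$, the form $kf$ has $m$ disjoint monomials whose coefficients have modulus at least $c$. Let $\cG^-$ be the set of $g \in \cG$ with $\|g\|_{\op} \le 1$. Any such $g$ can be written as $k'\diag(t_1,\ldots,t_n)k$, with $k,k' \in \cG$ unitary and $0<t_i \le 1$. If $x_{T_1},\ldots,x_{T_m}$ are the monomials of $kf$ just described, then
\[
\|gf\| \ge c\max_j \prod_{i \in T_j} t_i \ge c\,|\det g|^{1/m}.
\]
The infimum of $\|gf\|/|\det g|^{1/m}$ over $\cG^-$ is therefore positive. Take a minimizing sequence $g_1,g_2,\ldots$ such that $g_jf/\|g_jf\|$ converges, and let $h$ be the limit. Then (S1) holds, and $\dim\Ann(f) \le \dim\Ann(h)$ by lower semicontinuity of rank. For $a \in \cG^-$, we have $ag_j \in \cG^-$. Comparing the ratios for $ag_j$ and $g_j$ and passing to the limit gives
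\begin{equation} \label{eq:minimal}
\|ah\| \ge |\det a|^{1/m}.
\end{equation}

Let $k \in \cG$ be unitary, and take $a$ to be $k$ followed by the scaling of $x_i$ by $t \in (0,1)$. Then \eqref{eq:minimal} becomes $1-(1-t^2)\|\theta_i(kh)\|^2 \ge t^{2/m}$. Letting $t \to 1$, we find $\|\theta_i(kh)\|^2 \le 1/m$. The case $k=1$ is (S2).

Now let $R=\Lambda$, and let $z \in \bC^n$ be a unit vector. The entries of $F_1z$ are $\langle h,x_J\ell \rangle$, where $\ell=\sum_i \bar{z}_i x_i$. In other words, $F_1z$ is the image of $h$ under the adjoint of right multiplication by $\ell$. Choosing a unitary $k$ with $k\ell=x_1$, we see that $\|F_1z\|=\|\theta_1(kh)\|$. Thus $\|F_1\|_{\op}^2 \le 1/m$. The matrix $F_{d-1}$ is the negative of the transpose of $F_1$. Since $d \le 4$, this accounts for all odd $u$, and so (S3) holds.
\end{proof}

For the rest of this section, $h$ is a $\delta$-spread form of degree $d$. We let $L$ be multiplication by $h$, and put $\Gamma=LL^*-L^*L$.

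\begin{proposition} \label{prop:lower}
The function $S \mapsto \|Lx_S\|^2$ is $\delta$-Lipschitz and has average $2^{-d}$.
\end{proposition}

\begin{proof}
This function is $\sum_T [T \cap S=\emptyset]\,|h_T|^2$, so the claims follow from (S2) and (S1).
\end{proof}

\begin{proposition} \label{prop:upper}
We have $\|L^*Lx_S\| \le 2^d$ for all $S$. Moreover, there is a $2^d\delta$-Lipschitz function $\psi$ with $\bE\psi \le 2^{d+1}\sqrt{\delta}$ such that $\|\Gamma x_S\| \le \psi(S)$ for all $S$.
\end{proposition}

\begin{proof}
Let $X_T$ be left multiplication by $x_T$. Expand $LL^*$ and $L^*L$ as sums over pairs $(T,T')$ of sets of size $d$, and write $U=T \cap T'$, $J=T \setminus U$, and $J'=T' \setminus U$. Since $h_Tx_T=\langle h,x_Jx_U \rangle x_Jx_U$, the contributions of this pair to $LL^*$ and $L^*L$ are the matrix entry $(v_Uv_U^*)_{J,J'}$ times
\[
X_JX_UX_U^*X_{J'}^* \qquad \text{and} \qquad X_U^*X_{J'}^*X_JX_U,
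\]
respectively. For $i \ne j$, each of $X_{\{i\}},X_{\{i\}}^*$ commutes with each of $X_{\{j\}},X_{\{j\}}^*$ up to the sign $\eta$. We also have $|J|=|J'|=d-|U|$ and $\eta^d=1$. The two operators above are thus equal to
\[
X_JX_{J'}^* \cdot X_UX_U^* \qquad \text{and} \qquad \eta^{|U|}X_JX_{J'}^* \cdot X_U^*X_U.
\]
On $x_S$, the operator $X_UX_U^*$ acts by $[U \subset S]$, while $X_U^*X_U$ acts by $[U \cap S=\emptyset]$.

Fix $S$. For scalars $\alpha=(\alpha_U)$, put
\[
y(\alpha)=\sum_{u=0}^d \ \sum_{\substack{|J|=|J'|=d-u \\ J \cap J'=\emptyset}} \Big(\sum_{|U|=u}\alpha_U v_Uv_U^*\Big)_{J,J'} X_JX_{J'}^*x_S.
\]
Sets $U$ that meet $J \cup J'$ contribute zero here. We have therefore shown that $LL^*x_S=y(\alpha)$ for $\alpha_U=[U \subset S]$, and that $L^*Lx_S=y(\alpha)$ for $\alpha_U=\eta^{|U|}[U \cap S=\emptyset]$. For disjoint $J$ and $J'$, the vector $X_JX_{J'}^*x_S$ is zero unless $J' \subset S$ and $J \cap S=\emptyset$, in which case it is $\pm x_{(S \setminus J') \cup J}$. These monomials are distinct for distinct pairs $(J,J')$. Hence
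\begin{equation} \label{eq:y}
\|y(\alpha)\| \le \sum_{u=0}^d \Big\|\sum_{|U|=u}\alpha_U v_Uv_U^*\Big\|_2.
\end{equation}
Since $\|v_Uv_U^*\|_2=w_U$, we get $\|L^*Lx_S\| \le \sum_U w_U=2^d$ from \eqref{eq:weights}.

Next, put $\chi_U(S)=[U \subset S]-\eta^{|U|}[U \cap S=\emptyset]$. As $\chi_\emptyset=0$, inequality \eqref{eq:y} shows that $\|\Gamma x_S\|$ is at most
\[
\psi(S)=\sum_{u=1}^d \|B_u(S)\|_2, \qquad \text{where} \quad B_u(S)=\sum_{|U|=u}\chi_U(S)\,v_Uv_U^*.
\]
Adding $i$ to $S$ changes $\chi_U(S)$ only if $i \in U$, and then by at most $2$. By \eqref{eq:weights}, it changes $\psi(S)$ by at most $2\sum_{U \ni i}w_U \le 2^d\delta$.

It remains to bound $\bE\psi$. Let $|U|=u \ge 1$. Then $\bE\chi_U=(1-\eta^u)2^{-u}$ and $\bE\chi_U^2=2^{1-u}$. The matrix $\bE B_u=(1-\eta^u)2^{-u}F_uF_u^*$ thus vanishes unless $R=\Lambda$ and $u$ is odd. In that case, (S3) gives $\|F_uF_u^*\|_2 \le \|F_u\|_{\op}\|F_u\|_2 \le \sqrt{\delta}\,\binom{d}{u}^{1/2}$. So in all cases
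\[
\|\bE B_u\|_2 \le \binom{d}{u}\sqrt{\delta}.
\]
For sets $U$ and $U'$ of size $u$, the covariance of $\chi_U$ and $\chi_{U'}$ has modulus at most $2^{1-u}$, and is zero if $U$ and $U'$ are disjoint. The Hilbert--Schmidt inner product of $v_Uv_U^*$ and $v_{U'}v_{U'}^*$ lies between $0$ and $w_Uw_{U'}$. Using \eqref{eq:weights} once more,
\[
\bE\|B_u-\bE B_u\|_2^2 \le 2^{1-u}\sum_{U \cap U' \ne \emptyset}w_Uw_{U'} \le 2^{1-u}\binom{d}{u} \cdot u\binom{d-1}{u-1}\delta \le \binom{d}{u}^2\delta.
\]
Hence $\bE\|B_u\|_2 \le 2\binom{d}{u}\sqrt{\delta}$, and summing over $u$ completes the proof.
\end{proof}

\section{The slope theorem}

\subsection{Statement and a consequence}

We now combine the three preceding sections.

\begin{theorem} \label{thm:slope}
Let $h$ be a $\delta$-spread form of degree $d$, and let $I$ be a non-zero ideal with $hI=0$. Then
\[
\mu(I)+1 \ge 2^{-6d-8}\delta^{-1/2}.
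\]
\end{theorem}

The proof is given in \S\ref{ss:proof}. The applications use the theorem in the following form.

\begin{corollary} \label{cor:ann}
If $h$ is a $\delta$-spread form of degree $d$, then $\dim\Ann(h) \le c_d\sqrt{\delta}\,2^n$.
\end{corollary}

\begin{proof}
Let $\epsilon=2^{-n}\dim\Ann(h)$. Proposition~\ref{prop:duality} gives $\mu(\Ann(h))+1 \le d/\epsilon$. Now apply the theorem with $I=\Ann(h)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slope}} \label{ss:proof}

Let $L$ be multiplication by $h$ and let $\Gamma=LL^*-L^*L$. Put $\mu=\mu(I)$ and $D=\dim I$. Apply Proposition~\ref{prop:degen} with $f=h$. Since $\rho(I)=0$, we obtain a monomial ideal $M$ of dimension $D$ and slope $\mu \ge 0$ with
\begin{equation} \label{eq:total}
\sum_{r \ge 1}\dim h^rM \le 2\mu D.
\end{equation}
For $r \ge 0$, let $P_r$ be the orthogonal projection of $R$ onto $h^rM$. These subspaces decrease with $r$. We will bound $\|LP_0\|_2^2$ from below, show that $\|LP_r\|_2^2$ is small once $r$ is large compared to $\mu$, and show that it can drop only slightly at each step.

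\begin{lemma} \label{lem:start}
We have $\|LP_0\|_2^2 \ge (2^{-d}-\delta\mu)D$.
\end{lemma}

\begin{proof}
The left side is $D\cdot\bE_M\|Lx_S\|^2$. Apply Propositions~\ref{prop:harris} and~\ref{prop:lower}.
\end{proof}

\begin{lemma} \label{lem:end}
For $r \ge 1$, we have $\|LP_r\|_2^2 \le 2^d\sqrt{2\mu/r}\,D$.
\end{lemma}

\begin{proof}
The terms of \eqref{eq:total} are weakly decreasing, so $\|P_r\|_2^2=\dim h^rM \le 2\mu D/r$. Proposition~\ref{prop:upper} gives $\|L^*LP_0\|_2^2 \le 4^dD$. Since $P_0P_r=P_r$, the Cauchy--Schwarz inequality yields
\[
\|LP_r\|_2^2=\tr(P_rL^*LP_0) \le \|P_r\|_2\,\|L^*LP_0\|_2 \le 2^d\sqrt{2\mu/r}\,D. \qedhere
\]
\end{proof}

The next lemma rests on the standard formula for the trace of a self-commutator on an invariant subspace.

\begin{lemma} \label{lem:drop}
For $r \ge 1$, we have $\|LP_{r-1}\|_2^2-\|LP_r\|_2^2 \le 2^d(2\sqrt{\delta}+\delta\mu)D$.
\end{lemma}

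\begin{proof}
Write $P=P_r$ and $Q=P_{r-1}-P_r$. Then $Q$ is an orthogonal projection, and the left side of the inequality is $\|LQ\|_2^2$. Since $L$ maps $h^{r-1}M$ onto $h^rM$, we have $LP=PLP$ and $LQ=PL(1-P)Q$. Therefore
\[
\|LQ\|_2^2 \le \|PL(1-P)\|_2^2=\|PL\|_2^2-\|PLP\|_2^2=\|PL\|_2^2-\|LP\|_2^2=\tr(P\Gamma).
\]
The image of $P$ lies in $M$, and so
\[
\tr(P\Gamma)=\sum_{x_S \in M}\langle P\Gamma x_S,x_S \rangle \le \sum_{x_S \in M}\|\Gamma x_S\| \le D\cdot\bE_M\psi,
\]
with $\psi$ as in Proposition~\ref{prop:upper}. By Proposition~\ref{prop:harris}, we have $\bE_M\psi \le 2^{d+1}\sqrt{\delta}+2^d\delta\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Suppose to the contrary that $(\mu+1)\sqrt{\delta}<2^{-6d-8}$. Then $\delta\mu \le \sqrt{\delta} \le 2^{-d-2}$. Let $r=\lfloor 2^{4d+5}\mu \rfloor+1$. Lemmas~\ref{lem:start} and~\ref{lem:end} give
\[
\|LP_0\|_2^2-\|LP_r\|_2^2 \ge (2^{-d}-2^{-d-2}-2^{-d-2})D=2^{-d-1}D.
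\]
On the other hand, $r$ applications of Lemma~\ref{lem:drop} give
\[
\|LP_0\|_2^2-\|LP_r\|_2^2 \le r\,2^{d+2}\sqrt{\delta}\,D \le 2^{5d+7}(\mu+1)\sqrt{\delta}\,D<2^{-d-1}D.
\]
This is a contradiction.
\end{proof}

\section{Applications}

\subsection{The square-free algebra}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Diagonal matrices do not change the set of monomials appearing in $f$, so Proposition~\ref{prop:scale} applies. Let $h$ be the $(1/m)$-spread form that it provides. By Corollary~\ref{cor:ann},
\[
\dim\bA/(f)=\dim\Ann(f) \le \dim\Ann(h) \le c_d\,2^n/\sqrt{m}. \qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{thm:alg} holds over every field of characteristic~$0$, since the coefficients of $f$ generate a subfield that embeds in $\bC$. It fails in characteristic~$p$: there $f^p=0$, and so $\dim\bA/(f) \ge 2^n/p$.
\end{remark}

\subsection{Local Hamiltonians}

Let $e_1,\ldots,e_q$ be the standard basis of $\bC^q$, and let $E$ be the matrix that sends $e_1$ to $e_2$ and kills the other basis vectors. For $T \subset [n]$, let $E_T$ be the operator on $(\bC^q)^{\otimes n}$ that acts by $E$ on each factor in $T$.

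\begin{lemma} \label{lem:symbol}
Let $H$ be $d$-local, and let $T_1,\ldots,T_m$ be disjoint sets of size $d$ with $H_{T_j} \ne 0$. Then there are scalars $f_T$, with $f_{T_j} \ne 0$ for all $j$, such that
\[
\dim\ker H \le \dim\ker\sum_{|T|=d}f_TE_T.
\]
\end{lemma}

\begin{proof}
For $g \in \GL_q(\bC)$ and $a \in \fsl_q$, let $\phi_g(a)$ be the $(2,1)$ entry of $gag^{-1}$. If $\phi_g(a)=0$ for all $g$, then $\xi(av)=0$ for every vector $v$ and functional $\xi$ with $\xi(v)=0$. In that case every non-zero vector is an eigenvector of $a$, so $a$ is a scalar, and hence zero. The $\phi_g$ therefore span the dual of $\fsl_q$, and their tensor products span the dual of $\fsl_q^{\otimes d}$. As the $T_j$ are disjoint, we can choose $g_1,\ldots,g_n$ such that the numbers
\[
f_T=\Big(\bigotimes_{i \in T}\phi_{g_i}\Big)(H_T)
\]
are non-zero for $T=T_1,\ldots,T_m$.

Let $D_t=\diag(t^{-1},t,1,\ldots,1)$. Conjugation by $D_t$ multiplies $E$ by $t^2$, and every other matrix unit by a smaller power of $t$. Put $G_t=\bigotimes_{i=1}^n D_tg_i$. As $t \to \infty$, the operator $t^{-2d}G_tH_TG_t^{-1}$ tends to $f_TE_T$ if $|T|=d$, and to $0$ if $|T|<d$. The lemma follows from lower semicontinuity of rank.
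\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Apply Lemma~\ref{lem:symbol} to $H-\lambda$, and put $f=\sum_T f_Tx_T$ and $N=\sum_T f_TE_T$. It suffices to bound $\dim\ker N$.

Let $x$ act on $\bC^q$ through $E$. Then $\bC^q$ is the sum of one copy of $\bC[x]/(x^2)$ and $q-2$ lines killed by $x$. For $W \subset [n]$, let $\bA_W$ be the square-free algebra on the variables indexed by $W$, and let $f_W$ be obtained from $f$ by setting the other variables to zero. Then $(\bC^q)^{\otimes n}$ is the direct sum, over all $W$, of $(q-2)^{n-|W|}$ copies of $\bA_W$, and $N$ acts on each copy as multiplication by $f_W$. Consequently $q^{-n}\dim\ker N$ is the expected value of $2^{-|W|}\dim\bA_W/(f_W)$, where $W$ contains each site independently with probability $2/q$.

Let $Y$ be the number of $j$ with $T_j \subset W$. It is binomial with parameters $m$ and $p=(2/q)^d$. Theorem~\ref{thm:alg} gives
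\[
2^{-|W|}\dim\bA_W/(f_W) \le c_d\sqrt{2/(Y+1)}
\]
when $Y \ge 1$, and this inequality is trivial when $Y=0$. The expected value of $1/(Y+1)$ is
\[
\frac{1-(1-p)^{m+1}}{(m+1)p} \le \frac{1}{mp}.
\]
By concavity of the square root, $q^{-n}\dim\ker N \le c_d\sqrt{2/(mp)} \le c_d\sqrt{q^d/m}$.
\end{proof}

\begin{corollary}
If a $d$-local operator $H$ has an eigenspace of dimension at least $\epsilon q^n$, with $\epsilon>0$, then some set of at most $d\,c_d^2q^d\epsilon^{-2}$ sites meets every set $T$ of size $d$ with $H_T \ne 0$.
\end{corollary}

\begin{proof}
Take the union of a maximal family of pairwise disjoint such sets.
\end{proof}

\begin{example} \label{ex:sharp}
Let $\Pi$ be an orthogonal projection of rank one on $\bC^q$, and let $H=\sum_{j=1}^m\Pi^{\otimes T_j}$ for disjoint sets $T_j$ of size $d$. Then $H_{T_j}=(\Pi-1/q)^{\otimes T_j} \ne 0$. The eigenvalues of $H$ follow the binomial distribution with parameters $m$ and $q^{-d}$. Suppose $m \ge q^d$. By Chebyshev's inequality, three quarters of the mass lies on at most $5\sqrt{m/q^d}$ integers. Some eigenspace therefore has relative dimension at least $\frac{3}{20}\sqrt{q^d/m}$. Thus Theorem~\ref{mainthm} is sharp apart from the factor $c_d$, and exponential dependence on $d$ cannot be avoided.
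\end{example}

\begin{remark} \label{rmk:open}
We leave two questions open. The first is whether $c_d$ can be replaced by a polynomial in $d$. The second concerns small-ball estimates. Suppose that $H$ is Hermitian and that its $m$ disjoint terms have norm at least $1$. Does every interval of length $1$ contain only a fraction $O_{d,q}(1/\sqrt{m})$ of the spectrum? Our degenerations keep track of exact kernels only, and do not address this.
\end{remark}

\subsection{Fermions} \label{ss:fermion}

Let $n$ be even, and let $\gamma_1,\ldots,\gamma_n$ be Majorana operators on a space $V$ of dimension $2^{n/2}$. They satisfy $\gamma_i^2=1$ and $\gamma_i\gamma_j=-\gamma_j\gamma_i$ for $i \ne j$, and their ordered products $\gamma_T$ form a basis of $\End(V)$. The {\bf symbol} of an operator $H=\sum_{|T| \le d}a_T\gamma_T$ of degree $d$ is the element $f=\sum_{|T|=d}a_Tx_T$ of $\Lambda$.

Counting disjoint terms is not appropriate here, since a rotation of the $\gamma_i$ can turn $\gamma_1\gamma_2$ into an operator with many disjoint terms. We use instead the {\bf slice rank} of $f$, the least number of linear elements generating an ideal that contains $f$. The following theorem covers Hamiltonians with arbitrary two-body interactions, which are quartic in the $\gamma_i$.

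\begin{theorem} \label{thm:fermion}
Let $H \in \End(V)$ have degree $d \in \{2,4\}$, and suppose that its symbol has slice rank $s$. Then for every $\lambda \in \bC$ we have
\[
\frac{\dim\ker(H-\lambda)}{\dim V} \le c_d\sqrt{\frac{d}{s}}.
\]
\end{theorem}

\begin{proof}
Let $f$ be the symbol. Let $K \subset \End(V)$ be the kernel of left multiplication by $H-\lambda$, so that $\dim K=\dim V \cdot \dim\ker(H-\lambda)$. Filter $\End(V)$ by degree in the $\gamma_i$. The associated graded algebra is $\Lambda$, and the associated graded space of $K$ is killed by $f$. The left side of the inequality is thus at most $2^{-n}\dim\Ann(f)$.

Let $g \in \GL_n(\bC)$. The variables occurring in a maximal family of disjoint monomials of $gf$ generate an ideal containing $gf$. Such a family therefore has at least $\lceil s/d \rceil$ members. The result now follows from Proposition~\ref{prop:scale} and Corollary~\ref{cor:ann}.
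\end{proof}

To compute slice ranks in examples, we use the following bound. If $h$ is a form of norm $1$ and slice rank $s$, then $kh \in (x_1,\ldots,x_s)$ for some unitary $k$. The last paragraph of the proof of Proposition~\ref{prop:scale} shows that $\|\theta_i(kh)\| \le \|F_1\|_{\op}$, and so
\begin{equation} \label{eq:slice}
1 \le \sum_{i=1}^s\|\theta_i(kh)\|^2 \le s\,\|F_1\|_{\op}^2.
\end{equation}

\begin{example}
Let $n=4m$ and let $H=\sum_{j=1}^m\gamma_{T_j}$, where the $T_j$ are disjoint sets of size $4$. The spectrum of $H$ is distributed as a sum of $m$ independent signs, so some eigenspace has relative dimension $\Omega(1/\sqrt{m})$. For the normalized symbol, the columns of $F_1$ are orthogonal and have squared length $1/m$. By \eqref{eq:slice}, the slice rank is $m$. The dependence on $s$ in Theorem~\ref{thm:fermion} is therefore optimal.
\end{example}

\begin{example}
Theorem~\ref{thm:fermion} does not extend to $d=6$. Let $n=6m$, and split $[n]$ into $2m$ triples $T_j$. Put $A=\sum_{j \le m}\gamma_{T_j}$ and $B=\sum_{j>m}\gamma_{T_j}$. The $\gamma_{T_j}$ anticommute and square to $-1$, so $H=AB$ satisfies $H^2=-m^2$. One of its eigenspaces thus fills at least half of $V$. However, the columns of $F_1$ are again orthogonal of squared length $1/m$, and so the symbol has slice rank at least $m$. The condition that fails here is (S3) for $u=3$.
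\end{example}

\end{document}
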